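\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}
\newenvironment{pf}{\noindent{\bf Proof}.\enspace}{\hfill\rule{2mm}{2mm}\medskip}
\newenvironment{pfn}[1]{\noindent{\bf Proof of {#1}.\enspace}}{\hfill\rule{2mm}{2mm}\medskip}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\begin{document}

\title[Unique continuation for Skyrme and Faddeev solitons]
{Unique continuation and strict binding for Skyrme and Faddeev solitons}
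\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}
\noindent
The models of Skyrme \cite{Sk} and of Faddeev \cite{FN} describe nuclei and
knotted solitons as minimizers of the energy
\begin{equation}\label{eq:energy}
E(u)=\int_{\R^3}e(u)\,dx,\qquad
e(u)=|\n u|^2+\sum_{i<j}|\partial_iu\wedge\partial_ju|^2,
\end{equation}
among maps $u\in W^{1,2}_{\rm loc}(\R^3,\Sp^m)$ with prescribed topological
charge $Q(u)$. In the Skyrme model $m=3$ and the charge is the degree; in the
Faddeev model $m=2$ and the charge is the Hopf invariant:
$$
Q(u)=\frac1{2\pi^2}\int_{\R^3}\det(u,\partial_1u,\partial_2u,\partial_3u),
\qquad\text{respectively}\qquad
Q(u)=\frac1{16\pi^2}\int_{\R^3}F_u\cdot\curl^{-1}F_u .
$$
Here $F_u$ is the vector field dual to the pull-back of the area form. Other
positive coupling constants reduce to \eqref{eq:energy} by scaling. We set
$$
I_k=\inf\{E(u):\ E(u)<\infty,\ Q(u)=k\},
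$$
and we call \emph{soliton} a map which attains $I_k$ for some $k\neq0$.

The variational theory is due to Esteban \cite{E} and Esteban--M\"uller
\cite{EM} for $m=3$, and to Lin--Yang \cite{LY} for $m=2$; see also
\cite{AK,HLY}. We take two facts from it, both valid in either model.
\begin{itemize}
\item[(A)] If $E(u)<\infty$, then $Q(u)\in\Z$, and $\dive F_u=0$ when $m=2$
\cite{EM,LY,AK,HLY}.
\item[(B)] Every $k\ne0$ is a sum $k_1+\dots+k_n$ of nonzero integers such that
each $I_{k_i}$ is attained and $I_k\geq I_{k_1}+\dots+I_{k_n}$
\cite{E,EM,LY,HLY}.
\end{itemize}
By (B), compactness is a matter of strict binding inequalities
$I_{k+l}<I_k+I_l$. The first of them, $I_2<2I_1$, says that two unit
Skyrmions bind.

After an unpublished attempt by Castillejo and Kugler \cite{CK}, the binding
problem was studied by Manton, Schroers and Singer \cite{MSS}. They showed that
a Skyrme soliton has a \emph{nonzero} leading multipole at infinity, and that
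two solitons can be made to attract when the orders of their multipoles differ
by at most two. They assume, however, that $u$ and $\n u$ are H\"older
continuous in all of $\R^3$, with weighted bounds at infinity. The direct
method gives nothing of the kind, and they left open the problem of bridging
the gap between their analysis and the minimizers of \cite{E,EM}; see the
discussion after \cite[Theorem 2.1]{MSS}.

Regularity near infinity does not suffice for this purpose. Nor would
smoothness outside a closed null set, as is known for related polyconvex
integrals \cite{FH,EsMi}. Indeed a null set can separate $\R^3$, so a soliton
might be exactly constant outside a bounded region with singular boundary. Such
a soliton would exert no force at a distance. What is needed is unique
continuation \emph{across the singular set}, for a system whose coefficients
are only known to be integrable. This is our main result.

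We say that $u$ \emph{minimizes in} a ball $B$ if
$\int_Be(u)\le\int_Be(v)$ for every $\Sp^m$-valued $v\in W^{1,2}_{\rm loc}$
which coincides with $u$ outside $B$. A \emph{local minimizer} in an open set
$\Omega$ is a map $u\in W^{1,2}_{\rm loc}(\Omega,\Sp^m)$, with
$e(u)\in L^1_{\rm loc}$, which minimizes in some ball around each point.
Solitons are local minimizers (Lemma \ref{l:local}).

\begin{Theorem}\label{t:uc}
Let $m\geq2$, let $\Omega\subset\R^3$ be open and connected, and let
$u:\Omega\to\Sp^m$ be a local minimizer. If $u$ is constant on a set of
positive measure, then $u$ is constant in $\Omega$.
\end{Theorem}

\noindent Not even continuity of $u$ is assumed. As a consequence, the
multipole theorem of \cite{MSS} holds for the actual minimizers, and in both
models.

\begin{Theorem}\label{t:multipole}
Let $m\in\{2,3\}$ and let $u$ be a soliton. Then $u$ is real analytic outside a
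ball. Moreover there exist $p\in\Sp^m$, an integer $\ell\geq1$ and a nonzero
homogeneous harmonic polynomial $P:\R^3\to p^\perp$ of degree $\ell$ such that
\begin{equation}\label{eq:expansion}
u(x)=p+\frac{P(x)}{|x|^{2\ell+1}}+\mathcal R(x),\qquad
|\mathcal R|+|x|\,|\n\mathcal R|=O\big(|x|^{-\ell-3/2}\big)
\quad\text{as }|x|\to\infty .
\end{equation}
\end{Theorem}

\noindent We call $\ell=\ell(u)$ the \emph{order} of the soliton. The
attraction theorem of \cite{MSS} then becomes unconditional, and extends to the
Faddeev model.

\begin{Theorem}\label{t:attr}
Let $m\in\{2,3\}$, and let $u_1,u_2$ be solitons of charges $k_1,k_2$. If
$|\ell(u_1)-\ell(u_2)|\le2$, then $I_{k_1+k_2}<I_{k_1}+I_{k_2}$.
\end{Theorem}

Two copies of one soliton always have the same order. This leads to strict
inequalities which require no hypothesis at all.

\begin{Theorem}\label{t:binding}
Let $m\in\{2,3\}$ and $k\neq0$.
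\begin{itemize}
\item[\rm(i)] For every integer $j\geq2$ we have $I_{jk}<j\,I_k$. In
particular $I_2<2I_1$, and the energy per unit charge $I_k/|k|$ has no minimum.
\item[\rm(ii)] In any decomposition as in {\rm(B)}, the orders of the $n$
solitons differ pairwise by at least three. Hence $I_k$ is attained, unless
some soliton has vanishing dipole, quadrupole and octupole moments.
\end{itemize}
\end{Theorem}

\noindent We do not prove that solitons are smooth everywhere. We also do not
exclude the alternative in (ii), so the attainability of every $I_k$ is not
settled here.

\medskip
The proof of Theorem \ref{t:uc} has two ingredients. The first is a bound for
the supremum of $\log(1+\dist(u,p)/r)$ in a ball of radius $r$, in which the
energy enters only through the square root of its logarithm. The second is that
the flux of $\dist(u,p)$ out of the set $\{u=p\}$ is a locally finite measure.
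Together they show that $u-p$ grows at most linearly, along a sequence of
scales, at a typical boundary point of $\{u=p\}$, and that the quartic term
disappears in the blow-up.

Section \ref{sec:el} collects preliminary facts. Section \ref{sec:contr}
contains the geometric construction behind the supremum bound, which is proved
in section \ref{sec:sup} together with a regularity criterion. Sections
\ref{sec:uc}--\ref{sec:bind} contain the proofs of the four theorems, in order.

\medskip\noindent
{\bf Notation.}
\begin{itemize}
\item[-] $B(x,r)$ is an open ball of $\R^3$, $B_r=B(0,r)$, and
$E(u;D)=\int_De(u)$.
\item[-] $\cH^s$ is Hausdorff measure. Suprema and oscillations are essential
ones.
\item[-] For matrices $F,G$ with columns $F_i,G_i\in\R^{m+1}$ we write
$F\wedge G=(F_i\wedge G_j+G_i\wedge F_j)_{i<j}$ and
$\Lambda^2F=\frac12F\wedge F$. We put $q=|\Lambda^2\n u|^2$, so that
$e(u)=|\n u|^2+q$. The same notation is used on other Riemannian domains.
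\item[-] $c,C$ are positive constants. In sections
\ref{sec:el}--\ref{sec:sup} they depend only on $m$.
\end{itemize}

\section{Local minimality and the Euler--Lagrange equation}\label{sec:el}

\noindent The charge densities are controlled by the energy, since
$|\det(u,\n u)|\le e(u)$ and $|F_u|^{3/2}\le e(u)$. Moreover the form
$\int F\cdot\curl^{-1}G$ is symmetric and continuous on divergence free fields
in $L^{3/2}(\R^3)$.

\begin{Lemma}\label{l:local}
There is $\e_*>0$ such that a soliton $u$ minimizes in every ball $B$ with
$E(u;B)\le\e_*$.
\end{Lemma}
\begin{pf}
Let $v=u$ outside $B$ and $E(v;B)\le E(u;B)$. By (A), it is enough to show that
$|Q(v)-Q(u)|<1$. This is clear if $m=3$.

If $m=2$, the field $a_0=\curl^{-1}(F_v-F_u)$ satisfies
$\|a_0\|_{L^3}\le C\e_*^{2/3}$, and it is a gradient $\n\chi$ outside $B$.
Extend $\chi$ to $B$ with $\|\n\chi\|_{L^3}\le C\|a_0\|_{L^3}$. Then
$a=a_0-\n\chi$ vanishes outside $B$, and
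$$
16\pi^2|Q(v)-Q(u)|=\Big|\int_Ba\cdot(F_u+F_v)\Big|\le C\e_*^{4/3}.
$$
\end{pf}

Define the cubic map $\cN$ by
$\cN(F)\cdot G=\langle\Lambda^2F,F\wedge G\rangle$, that is
$$
\cN(F)_i=\sum_j\big(|F_j|^2F_i-(F_i\cdot F_j)F_j\big),
\qquad\text{and put}\quad A=\n u+\cN(\n u).
$$
Then $|\cN(\n u)|\le C\sqrt q\,|\n u|$. The matrix
$M=\sum_iA_i\otimes\partial_iu$ is symmetric and nonnegative: its eigenvalues
are $\lambda_a^2(1+\sum_{b\neq a}\lambda_b^2)$, where $\lambda_a$ are the
singular values of $\n u$. Its trace is $A\cdot\n u=|\n u|^2+2q$. Thus $A$ and
$M$ are locally integrable.

Let $u$ be a local minimizer, and let $Y(x,y)\in\R^{m+1}$ be smooth with
compact support in $x$. Differentiating the energy of
$(u+tY(x,u))/|u+tY(x,u)|$ by dominated convergence, and using a partition of
unity, we get
\begin{equation}\label{eq:el}
\int A\cdot\n\big[Y(x,u)\big]\,dx=\int\big(Y(x,u)\cdot u\big)\,A\cdot\n u\,dx .
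\end{equation}
The choices $Y=Y(x)$ and $Y=\eta(x)\Theta y$ give, in the sense of
distributions,
\begin{equation}\label{eq:noether}
\dive A=-(A\cdot\n u)\,u,\qquad
\sum_i\partial_i(A_i\cdot\Theta u)=0\quad\text{for every skew matrix }\Theta .
\end{equation}

\section{A contraction lemma on the two-sphere}\label{sec:contr}

\noindent In this section $\Sigma$ is the unit sphere of $\R^3$ and
$\cS\subset\R^{m+1}$ is a round sphere of radius at least $1$, centered at the
origin. We fix $p\in\cS$ and put
$$
\psi=\log\big(1+\dist_{\cS}(\cdot,p)\big).
$$
Suppose that $v:\Sigma\to\cS$ is far from $p$ only on a very small set. We want
to remove these excursions within a thin shell. Linear interpolation is too
expensive, because it sweeps out area. We therefore first move $v$ slightly, so
that the excursions factor through a tree. We then contract along the tree,
which costs no quartic energy.

Building a tree from the components of distance spheres is a classical device
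of Gromov \cite{Gr}, see also \cite{Gu,Ba}. A related collapsing of planar sets
of small area appears in \cite{ACP}.

\begin{Lemma}\label{l:contr}
There is $c_0>0$ with the following property. Let $v\in W^{1,2}(\Sigma,\cS)$
and $U=\psi(v)$. Let $l\geq0$, $a,d>0$, $\cE\geq1$ satisfy
$$
\int_\Sigma e(v)\le\cE,\qquad |\{U>l\}|\le a,\qquad
\int_{\{U>l\}}|\n U|^2\le d^2,\qquad h:=(a\cE)^{1/4}\le c_0 .
$$
Then there is $H\in W^{1,2}(\Sigma\times(0,h),\cS)$ such that
$$
H(\cdot,0)=v,\qquad \psi(H(\cdot,h))\le l+d+Ch,\qquad
\int_{\Sigma\times(0,h)}e(H)\le Ch\,\cE .
$$
\end{Lemma}
\begin{pf}
Since $\Sigma$ is two-dimensional, there are smooth $v_n:\Sigma\to\cS$ with
$v_n\to v$ in $W^{1,2}$ \cite{SU}. Then $\Lambda^2\n v_n\to\Lambda^2\n v$ in
$L^1$. Also $U_n=\psi(v_n)\to U$ in $W^{1,2}$, because $\psi$ is Lipschitz and
smooth away from $\pm p$, and $\n v=0$ a.e. on $\{v=\pm p\}$. In the first
three steps $n$ is fixed and large.

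\medskip\noindent{\bf Step 1: the base.}
We have $|\{U_n>l+d/2\}|\le2a$, and the integral of $|\n U_n|$ on this set is
at most $d\sqrt a+o(1)$. By the coarea formula and Sard's theorem, there is
$s\in(l+d/2,l+d)$ such that $\{U_n=s\}$ consists of finitely many disjoint
smooth closed curves, of total length at most $3\sqrt a$.

As $a\le c_0^4$, each curve bounds an open disc whose area is at most $C$ times
its squared length. These discs are nested or disjoint, and their union $D$
satisfies $|D|\le Ca$. The set $O=\Sigma\setminus D$ is compact and connected,
and $U_n-s$ does not change sign on it. Since $O$ has large measure,
\begin{equation}\label{eq:base}
U_n\le l+d\quad\text{on }O .
\end{equation}

\noindent{\bf Step 2: the tree.}
Consider the Riemannian metric $g=dv_n\cdot dv_n+n^{-2}g_\Sigma$ and the
function $\varrho=\dist_g(\cdot,O)$. The map $v_n$ is $1$-Lipschitz for $g$,
and
$$
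{\rm area}_g(D)\le\int_D|\Lambda^2\n v|+o(1)\le C(a\cE)^{1/2}=Ch^2 .
$$
By the coarea formula we can choose $t_j\in(jh,(j+\frac12)h)$, for $j\geq1$,
with $\cH^1_g(\{\varrho=t_j\})\le Ch$.

Let $V$ be a component of $\{\varrho>t_j\}$. The set $\{\varrho\le t_j\}$ is
connected, hence so is $\Sigma\setminus V$. The sphere is unicoherent, so
$\partial V=\overline V\cap(\Sigma\setminus V)$ is connected. Its $g$-diameter
is therefore at most $\cH^1_g(\partial V)\le Ch$. Choose $x_V\in\partial V$ and
put $c_V=v_n(x_V)$.

If $\varrho(x)>t_j$, let $V_j(x)$ be the component of $\{\varrho>t_j\}$
containing $x$. A shortest path from $x$ to $O$ meets $\partial V_j(x)$ after
length $\varrho(x)-t_j$. Thus
\begin{equation}\label{eq:nodes}
|v_n(x)-c_{V_j(x)}|\le\varrho(x)-t_j+Ch .
\end{equation}
Applied at the point $x_{V_{j+1}(x)}$, this gives
$|c_{V_{j+1}(x)}-c_{V_j(x)}|\le Ch$ whenever $\varrho(x)>t_{j+1}$.

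For $\varrho(x)>t_1$, let $\gamma_x$ be the piecewise affine curve in
$\R^{m+1}$ determined by
$$
\gamma_x\equiv c_{V_1(x)}\ \text{ on }[0,t_2],\qquad
\gamma_x(t_{j+1})=c_{V_j(x)}\ \text{ for all $j$ with }t_j<\varrho(x).
$$
It is $C$-Lipschitz, its domain contains $[0,\varrho(x)]$, and
$|\gamma_x(\varrho(x))-v_n(x)|\le Ch$ by \eqref{eq:nodes}. Its restriction to
$[0,t_{j+1}]$ depends only on $V_j(x)$.

\medskip\noindent{\bf Step 3: the homotopy.}
Let $\chi=0$ on $[0,t_1]$, $\chi=1$ on $[t_2,\infty)$, and let $\chi$ be affine
in between. Put $\alpha(t)=\min\{2t/h,1\}$ and $\beta(t)=\min\{1,2-2t/h\}$.
Define $\tilde H_n(x,t)=v_n(x)$ if $\varrho(x)\le t_1$, and otherwise
$$
\tilde H_n(x,t)=v_n(x)+\alpha(t)\,\chi(\varrho(x))
\big[\gamma_x(\beta(t)\varrho(x))-v_n(x)\big].
$$
This map is Lipschitz. Indeed $\gamma_x$ is locally independent of $x$ away
from the null sets $\{\varrho=t_j\}$. Near a point of $\{\varrho=t_{j+1}\}$ all
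the curves agree on $[0,t_{j+1}]$, and
$(\varrho(x)-t_{j+1})^++(\varrho(y)-t_{j+1})^+\le\dist_g(x,y)$ unless $x,y$ lie
in one component of $\{\varrho>t_{j+1}\}$.

For $\xi$ tangent to $\Sigma$ we have $|\partial_\xi\tilde H_n|\le C|\xi|_g$.
For $t<h/2$ we have $|\partial_t\tilde H_n|\le C$. For $t>h/2$, the derivative
$\partial_t\tilde H_n$ vanishes where $\varrho<t_2$. Where $\varrho>t_2$ it is
bounded by $C\varrho/h$, and there $\tilde H_n=\gamma_x(\beta\varrho)$ has
differential of rank at most one a.e.

The image of $\tilde H_n$ lies within $Ch$ of $\cS$. Let $H_n$ be its radial
projection onto $\cS$. We have shown that
\begin{equation}\label{eq:minors}
|\Lambda^2\n H_n|\le C\big(|\Lambda^2\n v_n|+|\n v_n|+1\big).
\end{equation}
Since $\varrho$ vanishes outside $D$, the Sobolev inequality gives
$\int_\Sigma\varrho^2\le C|D|\int_\Sigma|\n\varrho|^2\le Ch^4$. Hence
$\int|\n H_n|^2\le Ch\cE$. Finally $H_n(\cdot,h)$ takes its values within $Ch$
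of $v_n(O)$, so $\psi(H_n(\cdot,h))\le l+d+Ch$ by \eqref{eq:base}.

\medskip\noindent{\bf Step 4: the limit.}
A subsequence of $H_n$ converges weakly in $W^{1,2}$ to a map $H$, and the
traces converge in $L^2$. The $2\times2$ minors converge as distributions,
while the right hand side of \eqref{eq:minors} converges in $L^1$. Therefore
$|\Lambda^2\n H|\le C(|\Lambda^2\n v|+|\n v|+1)$, and $H$ has the required
properties.
\end{pf}

\section{A supremum estimate and a regularity criterion}\label{sec:sup}

\noindent We now insert the homotopy in a shell, in the manner of Luckhaus
\cite{Lu}, and run a De Giorgi iteration.

\begin{Proposition}\label{p:sup}
Let $0<r\le1$, let $u$ minimize in $B(x_0,r)$, and let $p\in\Sp^m$. Put
$$
U(x)=\log\big(1+r^{-1}\dist(u(x_0+rx),p)\big),\qquad x\in B_1 .
$$
Let $\frac12\le\sigma<\tau\le1$, $K>0$ and $\cE\geq1$ satisfy
$\|U\|_{W^{1,2}(B_\tau)}\le K$ and $E(u;B(x_0,\tau r))\le r^3\cE$. Then
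\begin{equation}\label{eq:sup}
\sup_{B_\sigma}U\le CK\Big(\frac{\log Z}{\tau-\sigma}\Big)^{1/2},
\qquad\text{where}\quad Z=\frac{\cE}{(\tau-\sigma)\min\{K,1\}}\geq2 .
\end{equation}
\end{Proposition}
\begin{pf}
The map $v(x)=r^{-1}u(x_0+rx)$ minimizes in $B_1$ among maps into
$\cS=r^{-1}\Sp^m$, and $E(v;B_\tau)\le\cE$. We have $U=\log(1+f)$ with
$f=\dist_{\cS}(v,p/r)$.

For $0<\lambda\le1/r$, let $T:\cS\to\cS$ act in geodesic polar coordinates
around $p/r$ by keeping the direction and replacing the radius $t$ by
$\min\{t,\lambda,\frac12(\pi/r-t)\}$. This map is $1$-Lipschitz, and it is the
identity for $t\le\lambda$. For $t>\lambda$ it multiplies radial derivatives by
at most $\frac12$ in absolute value. Hence
\begin{equation}\label{eq:gain}
e(T\circ v)\le e(v)-\tfrac34|\n f|^2\,{\bf 1}_{\{f>\lambda\}} .
\end{equation}

\noindent{\bf Step 1: one truncation.}
Let $\sigma\le\sigma'<\tau'\le\tau$ and $\gamma=\tau'-\sigma'$. Let $l\geq2K$
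and $d>0$, and suppose that
$$
\int_{B_{\tau'}}|\n(U-l)^+|^2\le Y,\qquad \lambda:=\exp(l+3d)-1\le1/r .
$$
By Chebyshev's inequality, $(U-l)^+$ vanishes on half of $B_{1/2}$. Thus
$\|(U-l)^+\|^2_{W^{1,2}(B_{\tau'})}\le CY$. Choose
$s\in(\sigma'+\gamma/2,\tau')$ such that
$$
\int_{\partial B_s}e(v)\le C\cE/\gamma,\qquad
\|(U-l)^+\|^2_{W^{1,2}(\partial B_s)}\le CY/\gamma .
$$
Trudinger's inequality \cite{Tr} on $\partial B_s$ shows that
$\{U>l+d\}\cap\partial B_s$ has area at most $C\exp(-c\gamma d^2/Y)$. We apply
Lemma \ref{l:contr} to $v(s\,\cdot)$ at the level $l+d$, with
$$
h=C(\cE/\gamma)^{1/4}\exp(-c\gamma d^2/Y).
$$
This is allowed, and gives $\psi(H(\cdot,h))\le l+3d$, provided that
\begin{equation}\label{eq:cond}
CY\le\gamma d^2\qquad\text{and}\qquad h\le c\min\{\gamma,d\}.
\end{equation}
In that case $T\circ H(\cdot,h)=H(\cdot,h)$. Hence
$$
\tilde v(x)=\begin{cases}
H(x/|x|,\,s-|x|)& \text{if } s-h<|x|<s,\\
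T\circ H(x/|x|,\,|x|-s+2h)& \text{if } s-2h<|x|\le s-h,\\
T\circ v\big(sx/(s-2h)\big)& \text{if } |x|\le s-2h
\end{cases}
$$
is a competitor, and $E(\tilde v;B_s)\le(1+Ch)E(T\circ v;B_s)+Ch\cE/\gamma$.
Minimality, \eqref{eq:gain} and $|\n U|\le|\n f|$ yield
\begin{equation}\label{eq:step}
\int_{B_{\sigma'}}|\n(U-l-3d)^+|^2\le
C(\cE/\gamma)^{5/4}\exp(-c\gamma d^2/Y).
\end{equation}

\noindent{\bf Step 2: iteration.}
For a large constant $C_1$, define $d_0\geq K$ by
$(\tau-\sigma)d_0^2=2C_1K^2\log Z$, and let $L=2K+6d_0$. If
$\exp(L)-1>1/r$, then $U\le\log(1+\pi/r)\le\pi L$ and we are done.

Otherwise we start from the radius $\tau$ and the level $2K$, and use Step 1
repeatedly with
$$
\gamma_j=2^{-j-1}(\tau-\sigma),\qquad d_j=2^{-j}d_0,\qquad Y_j=16^{-j}K^2 .
$$
Then $\exp(-c\gamma_jd_j^2/Y_j)=Z^{-cC_12^j}$. On the other hand
$\cE/\gamma_j$, $1/\gamma_j$ and $1/d_j$ are at most $2^{j+1}Z$, and
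$Y_{j+1}\geq16^{-j-1}Z^{-2}$. So, for $C_1$ large, \eqref{eq:cond} holds for
all $j$, and the right hand side of \eqref{eq:step} is at most $Y_{j+1}$. In
the limit $(U-L)^+$ is constant in $B_\sigma$, hence zero.
\end{pf}

Suppose that $u$ minimizes in $B(x_0,r)$, with $r\le1$ and
$E(u;B(x_0,r))\le\e^2r^3\le r^3$. By Poincar\'e's inequality we can choose $p$
so that $K=C\e$ is admissible in Proposition \ref{p:sup}. We obtain
\begin{equation}\label{eq:osc}
\osc_{B(x_0,r/2)}u\le C\sqrt\e\;r .
\end{equation}
With this bound, the usual comparison with harmonic functions goes through.

\begin{Proposition}\label{p:reg}
There is $\e_0>0$ with the following property. Let $\e\le\e_0$ and $r\le1$. If
$u$ minimizes in $B(x_0,r)$ and $E(u;B(x_0,r))\le\e^3r^3$, then $u$ is real
analytic in $B(x_0,r/2)$ and $|\n u|\le\e$ there. If $r=1$, each derivative of
$u$ is bounded in $B(x_0,1/4)$ by a constant independent of $u$.
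\end{Proposition}
\begin{pf}
For a ball $B(z,s)\subset B(x_0,r)$ and a matrix $L$, put
$$
\Psi(s,L)=s\e^3+s^{-3}\int_{B(z,s)}
\big(|\n u-L|^2+|\Lambda^2\n u-\Lambda^2L|^2\big).
$$
{\bf Claim.} There is $\theta\in(0,\frac18)$ such that, if $|L|\le\e$ and
$\Psi:=\Psi(s,L)\le\e^2$, then $\Psi(\theta s,L')\le\Psi/4$ for some $L'$ with
$|L'-L|\le C\sqrt\Psi$.

\smallskip
We start with two algebraic inequalities. If $H=F-L$ and
$b=\Lambda^2F-\Lambda^2L$, then
$$
(\cN(F)-\cN(L))\cdot G=\langle b,F\wedge G\rangle+
\langle\Lambda^2L,H\wedge G\rangle,\qquad F\wedge H=2b-L\wedge H .
$$
For $|L|\le C\e$ it follows that
\begin{gather}
\label{eq:alg1}|\cN(F)-\cN(L)|\le C\e(|H|+|b|)+C|H||b|,\\
\label{eq:alg2}(\cN(F)-\cN(L))\cdot H\geq|b|^2-C\e^2|H|^2 .
\end{gather}

Let $v(x)=s^{-1}u(z+sx)$. Let $\varphi$ be $v-Lx$ minus its mean on $B_{1/2}$.
Then $\|\varphi\|_{L^6(B_{1/2})}\le C\sqrt\Psi$, and $|\varphi|\le C\sqrt\e$ on
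$B_{1/2}$ by \eqref{eq:osc}. By \eqref{eq:noether},
$$
-\Delta\varphi=\dive\big(\cN(\n v)-\cN(L)\big)+g,\qquad |g|\le2s\,e(v).
$$
By \eqref{eq:alg1} and $s\e^2\le\sqrt{\e\Psi}$, both $\cN(\n v)-\cN(L)$ and $g$
have $L^1(B_1)$ norm at most $C\sqrt{\e\Psi}$. Taking Newtonian potentials, we
write $\varphi=\varphi_0+\varphi_1$, with $\varphi_0$ harmonic and
$\|\varphi_1\|_{L^1(B_1)}\le C\sqrt{\e\Psi}$. Then
$\|\varphi_0\|_{C^2(B_{1/4})}\le C\sqrt\Psi$. Interpolation between $L^1$ and
$L^6$ gives $\int_{B_{1/4}}|\varphi_1|^2\le C\e^{2/5}\Psi$.

Put $L'=L+\n\varphi_0(0)$ and
$\varphi'=\varphi-\varphi_0(0)-\n\varphi_0(0)x$. Then
$$
\int_{B_{2\theta}}|\varphi'|^2\le C(\theta^7+\e^{2/5})\Psi,\qquad
\sup_{B_{2\theta}}|\varphi'|\le C\sqrt\e .
$$
The quantities $H'=\n v-L'$ and $b'=\Lambda^2\n v-\Lambda^2L'$ have
$L^2(B_1)$ norm at most $C\sqrt\Psi$. Let $\eta$ be a cut-off function between
$B_\theta$ and $B_{2\theta}$. The function $\eta^2\varphi'$ has the form
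$Y(x,u)$, so it is admissible in \eqref{eq:el}. Using
(\ref{eq:alg1}--\ref{eq:alg2}) with $L'$, and Young's inequality, we find
\begin{align*}
\int\eta^2(|H'|^2+|b'|^2)&\le C\int_{B_{2\theta}}
\Big(\frac{|\varphi'|^2}{\theta^2}+\frac{|\varphi'||H'||b'|}{\theta}
+s|\varphi'|\big(\e^2+|H'|^2+|b'|^2\big)\Big)\\
&\le C(\theta^5+\theta^{-2}\e^{2/5})\Psi .
\end{align*}
Thus $\Psi(\theta s,L')\le C(\theta+\theta^{-5}\e^{2/5})\Psi$. The claim
follows by choosing first $\theta$ and then $\e_0$.

\smallskip
For $z\in B(x_0,r/2)$ we have $\Psi(r/2,0)\le9\e^3$. The claim can be iterated
indefinitely, because the increments of $L$ add up to at most
$C\e^{3/2}\le\e$. By Campanato's theorem $u\in C^{1,\alpha}$, with uniform
bounds, and $|\n u|\le\e$. For such gradients the first system in
\eqref{eq:noether} is strongly elliptic. Schauder theory and Morrey's
analyticity theorem \cite{Mo} complete the proof.
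\end{pf}

\section{Proof of Theorem \ref{t:uc}}\label{sec:uc}

\noindent Blowing up at a typical point of a flux measure is familiar from free
boundary problems \cite{AC}. The logarithmic test function in Step 3 is that of
Moser \cite{Mos}.

\medskip
\begin{pfn}{Theorem \ref{t:uc}}
Let $p\in\Sp^m$ and $S=\{u=p\}$. Suppose that both $S$ and $\Omega\setminus S$
have positive measure.

Let $f=\dist(u,p)$, and let $\nu$ be the gradient of $\dist(\cdot,p)$ on
$\Sp^m\setminus\{\pm p\}$. Write $\partial_iu=\partial_if\,\nu+z_i$ with
$z_i\perp\nu$, and set
$$
\omega_{ij}=\partial_if\,z_j-\partial_jf\,z_i,\qquad
q_1=\sum_{i<j}|\omega_{ij}|^2\le q,\qquad W_i=\sum_j\omega_{ij}\cdot z_j .
$$
Then $A_i\cdot\nu=\partial_if+W_i$. The radial part of $M$ and the rest of its
trace are
$$
M_\nu=|\n f|^2+q_1,\qquad M_\perp=|z|^2+2q-q_1 .
$$
All these quantities are set to zero on $\{u=\pm p\}$, where $\n u=0$ a.e.
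Since $|W|^2\le2q_1|z|^2$, we have
\begin{equation}\label{eq:perp}
|W|\le M_\perp,\qquad q\le M_\perp,\qquad e(u)\le|\n f|^2+M_\perp .
\end{equation}
Fix a smooth $\vartheta:[0,\pi]\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\pi]$.

\medskip\noindent{\bf Step 1: the flux measure.}
For $g\in C_c^\infty(0,\pi)$ and $\eta\in C_c^\infty(\Omega)$, equation
\eqref{eq:el} with $Y=\eta\,g(f)\nu$ reads
\begin{equation}\label{eq:radial0}
\int g(f)(\n f+W)\cdot\n\eta+\eta\big(g'(f)M_\nu+g(f)\cot f\,M_\perp\big)=0 .
\end{equation}
Let $\zeta$ be smooth and nondecreasing, with $\zeta=0$ near $0$ and $\zeta=1$
on $[1,\infty)$. Take $\eta\geq0$ and $g(t)=\vartheta(t)\zeta(t/\delta)$. We
find that the nonnegative functions
$$
\delta^{-1}\zeta'(f/\delta)M_\nu\qquad\text{and}\qquad
\zeta(f/\delta)\cot f\,M_\perp{\bf 1}_{\{f<1\}}
$$
are bounded in $L^1_{\rm loc}$ as $\delta\to0$. Along a sequence, the first
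converges to a Radon measure $\mu_0\geq0$. The bound for the second shows that
$$
\kappa:=e(u)+M_\perp/f\in L^1_{\rm loc}(\Omega).
$$
By \eqref{eq:perp}, each of $|W|$, $q$ and $M_\perp$ is at most $f\kappa$.

Now let $g$ be any smooth function on $[0,\pi]$ which vanishes on $[2,\pi]$.
Using $g(t)\zeta(t/\delta)$ in \eqref{eq:radial0} and passing to the limit, we
obtain
\begin{equation}\label{eq:radial}
\int g(f)(\n f+W)\cdot\n\eta+\eta\big(g'(f)M_\nu+g(f)\cot f\,M_\perp\big)
=-g(0)\int\eta\,d\mu_0 .
\end{equation}

\noindent{\bf Step 2: choice of a point.}
Let $\partial_*S$ be the set of points of $\Omega$ at which both $S$ and its
complement have positive upper density. Then $\cH^2(\partial_*S)>0$. Otherwise
Federer's criterion \cite[4.5.11]{Fe} would show that $S$ has zero perimeter in
$\Omega$, and ${\bf 1}_S$ would be constant.

By the density theorem for Radon measures \cite[Theorem 2.56]{AFP}, at
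$\cH^2$-a.e. point $x_0$ we have
\begin{equation}\label{eq:density}
\mu_0(B(x_0,r))=O(r^2),\qquad \int_{B(x_0,r)}\kappa=o(r^2)
\qquad\text{as }r\to0 .
\end{equation}
We choose such a point in $\partial_*S$ and take it as the origin. From now on
$r$ runs through a sequence tending to $0$ along which
$|S\cap B_{r/2}|\geq cr^3$. Constants may depend on $u$ and on the point, but
not on $r$. We put $U(x)=\log(1+f(rx)/r)$.

\medskip\noindent{\bf Step 3: $U$ is bounded in $W^{1,2}(B_1)$.}
Use \eqref{eq:radial} with $g(t)=\vartheta(t)/(t+r)$ and with $\eta^2$, where
$\eta$ is a cut-off function between $B_r$ and $B_{2r}$. We have
$$
|W|/(f+r)\le\kappa,\qquad
|\vartheta'(f)|M_\nu+\vartheta(f)|\cot f|M_\perp\le C\kappa .
$$
We absorb the term containing $\n f\cdot\n\eta$, and we use
$|\n f|^2\le\kappa$ on $\{f>1\}$. This gives
$$
\int_{B_r}\frac{|\n f|^2}{(f+r)^2}\le
Cr+\frac Cr\Big(\mu_0(B_{2r})+\int_{B_{2r}}\kappa\Big)\le Cr .
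$$
Hence $\int_{B_1}|\n U|^2\le C$. Since $U$ vanishes on a set of measure at
least $c$, it follows that $\|U\|_{W^{1,2}(B_1)}\le C$.

\medskip\noindent{\bf Step 4: $U$ is bounded in $B_{3/4}$.}
Let $L(\tau)=\sup_{B_\tau}U$, which is finite for each $r$, and let
$\frac12\le\sigma<\tau\le1$. Use \eqref{eq:radial} with $g(t)=t\vartheta(t)$
and with $\eta^2$, where $\eta$ is now a cut-off function between
$B_{\sigma r}$ and $B_{\tau r}$. On $\{f\le1\}$ the term containing $M_\perp$
has a favorable sign, and on $\{f>1\}$ we have $e(u)\le f\kappa$. Together with
\eqref{eq:perp} and \eqref{eq:density}, this yields
\begin{equation}\label{eq:cacc}
E(u;B_{\sigma r})\le
C\int_{B_{\tau r}}\big(f^2|\n\eta|^2+f^2|\n\eta|\kappa+f\kappa\big)
\le\frac{C\exp(2L(\tau))}{(\tau-\sigma)^2}\,r^3 .
\end{equation}
We use \eqref{eq:cacc} with the radii $\frac{\sigma+\tau}2,\tau$, and then
Proposition \ref{p:sup} with the radii $\sigma,\frac{\sigma+\tau}2$. We obtain
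$$
L(\sigma)\le\frac C{(\tau-\sigma)^{1/2}}
\Big(L(\tau)+\log\frac C{\tau-\sigma}\Big)^{1/2}
\le\frac12L(\tau)+\frac C{\tau-\sigma}.
$$
The standard iteration lemma \cite[Lemma 6.1]{Gi} gives $L(3/4)\le C$. By
\eqref{eq:cacc}, \eqref{eq:density} and $q\le f\kappa$, we conclude that
\begin{equation}\label{eq:linear}
\sup_{B_{r/2}}f\le Cr,\qquad E(u;B_{r/2})\le Cr^3,\qquad
\int_{B_{r/2}}q=o(r^3).
\end{equation}

\noindent{\bf Step 5: blow-up.}
By \eqref{eq:linear}, the maps $w_r(x)=(u(rx)-p)/r$ are bounded in
$L^\infty\cap W^{1,2}(B_{1/2})$, and $\cN(\n w_r)\to0$ in $L^1(B_{1/2})$. After
rescaling, the right hand side of \eqref{eq:el} carries a factor $r$. Hence a
subsequence of $w_r$ converges in $L^2$ to a harmonic function. This function
vanishes on a set of measure at least $c$, so it is zero.

Testing the equation with $\eta^2w_r$, we get
$$
\int_{B_{1/4}}e(w_r)\le
C\int_{B_{1/2}}|w_r|\big(|\n w_r|+|\cN(\n w_r)|+r\,e(w_r)\big)\to0 .
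$$
By Proposition \ref{p:reg}, $u$ is analytic in a ball around the origin. It
equals $p$ on a subset of positive measure of this ball, hence on the whole
ball. This contradicts $0\in\partial_*S$.
\end{pfn}

\section{Behavior at infinity and proof of Theorem \ref{t:multipole}}
\label{sec:inf}

\begin{pfn}{Theorem \ref{t:multipole}}
We have $E(u;B(x,1))\to0$ as $|x|\to\infty$. By Lemma \ref{l:local} and
Proposition \ref{p:reg}, $u$ is analytic outside a ball, its derivatives are
bounded there, and $\n u\to0$. By Sobolev's inequality $u-p\in L^6$ for some
$p\in\Sp^m$, and so $u\to p$. For large $|x|$ we write $u=\exp_pw$, with
$w\in p^\perp$.

By \eqref{eq:noether}, the $p^\perp$-valued current
\begin{equation}\label{eq:J}
J_i=(u\cdot p)A_i-(A_i\cdot p)u
\end{equation}
is divergence free in $\R^3$. For large $|x|$ it has the form
\begin{equation}\label{eq:Jw}
J=\n w+a(w,\n w)\n w,\qquad |a|\le C(|w|^2+|\n w|^2),
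\end{equation}
with $a$ smooth. The first equation in \eqref{eq:noether}, written in normal
coordinates, gives
\begin{equation}\label{eq:lap}
|\Delta w|\le C|\n w|^2\big(|w|+|\n w|+|\n^2w|\big).
\end{equation}

\noindent{\bf Step 1: a first rate of decay.}
We regard $\dive J=0$ as a linear system for $w$. Its coefficients tend to the
identity and have bounded derivatives. The interior $W^{1,4}$ estimate for
small bounded perturbations of the Laplacian, applied in $B(x,|x|/2)$, gives
$|w(x)|\le C|x|^{-1/2}$, because $w\in L^6$. Schauder estimates in unit balls
give the same bound for $\n w$ and $\n^2w$. Hence $\Delta w=O(|x|^{-3/2})$.

We now use twice the inequality
$$
|\n w(x)|\le C\sup_{B(x,s)}\big(s^{-1}|w|+s|\Delta w|\big).
$$
With $s=|x|^{1/2}$ it gives $\n w=O(|x|^{-1})$, and thus
$\Delta w=O(|x|^{-5/2})$. With $s=|x|/2$ it then gives $\n w=O(|x|^{-3/2})$. By
\eqref{eq:lap}, $|\Delta w|\le C|x|^{-2}|\n w|$.

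\medskip\noindent{\bf Step 2: the expansion.}
Suppose that $|w|+|x||\n w|=O(|x|^{-j-1/2})$ for an integer $j\geq0$. By Step 1
this holds for $j=0$. Then $\Delta w=O(|x|^{-j-7/2})$. We cut $w$ off inside a
large ball, represent it as a Newtonian potential, and expand the kernel to
order $j$. The terms of order less than $j$ vanish by the assumed decay. So
$$
w=\frac{P_j(x)}{|x|^{2j+1}}+\mathcal R_j,\qquad
|\mathcal R_j|+|x||\n\mathcal R_j|=O(|x|^{-j-3/2}),
$$
where $P_j$ is a homogeneous harmonic polynomial of degree $j$. If $P_j=0$, we
repeat the argument with $j+1$.

The flux of $J$ through large spheres is zero, so $P_0=0$ by \eqref{eq:Jw}.
Therefore the first nonzero $P_j$, if there is one, gives
\eqref{eq:expansion}.

\medskip\noindent{\bf Step 3: some $P_j$ is nonzero.}
Otherwise $w$ and $\n w$ decay faster than every power of $|x|$. The Kelvin
transform $w^*(y)=|y|^{-1}w(y/|y|^2)$ then vanishes to infinite order at $0$.
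By \eqref{eq:lap} it satisfies $|\Delta w^*|\le C(|w^*|+|\n w^*|)$. By
Aronszajn's theorem \cite{Ar}, which applies to vector valued functions,
$w^*=0$ near $0$. Thus $u=p$ outside a ball. Theorem \ref{t:uc} gives
$u\equiv p$, which contradicts $Q(u)\neq0$.
\end{pfn}

\section{Interaction estimates and proof of Theorem \ref{t:attr}}
\label{sec:inter}

\noindent We follow the strategy of \cite{CK,MSS}. Their product ansatz uses
the group structure of $\Sp^3$. We replace it by a rotation of the target,
which is also available for $\Sp^2$.

Let $u_1,u_2$ be solitons of charges $k_1,k_2$ with the same limit $p$. Let
$\ell_1,\ell_2$ be their orders and $P_1,P_2$ their leading polynomials. We put
$$
\ell=\min\{\ell_1,\ell_2\},\qquad n=\ell_1+\ell_2+1 .
$$
For a unit vector $\xi$, let $H_\xi$ be the homogeneous part of degree $\ell_1$
in the Taylor series at $0$ of $P_2(x-4\xi)|x-4\xi|^{-2\ell_2-1}$. We call a
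map $v$ of finite energy \emph{tame} if it is $C^1$ outside a ball and
$|v-p|+|x||\n v|=O(|x|^{-2})$ for some $p$. Solitons are tame by Theorem
\ref{t:multipole}.

\begin{Lemma}\label{l:inter}
If $|\ell_1-\ell_2|\le2$, then for large $R$ there is a tame map $v_R$ of
charge $k_1+k_2$ such that
$$
E(v_R)=E(u_1)+E(u_2)-2(2\ell_1+1)R^{-n}\int_{\partial B_1}P_1\cdot H_\xi
+o(R^{-n}).
$$
\end{Lemma}
\begin{pf}
The hypothesis says that $n\le2\ell+3$. So errors of size $R^{-2\ell-4}$ or
$R^{-4\ell-3}$ are $o(R^{-n})$.

We translate $u_2$ by $4R\xi$, and set $D_1=B_R$, $D_2=B(4R\xi,R)$ and
$D=\R^3\setminus(D_1\cup D_2)$. Outside $D_j$ we write $u_j=\exp_pw_j$, and we
let $h_j$ be the leading term of $w_j$. For $w\in p^\perp$ let $\hat w$ be the
skew matrix $\hat wy=(y\cdot p)w-(y\cdot w)p$. For small $w,w'$ we have
$$
\exp(\hat w')\exp_pw=\exp_p\big(w+w'+\Gamma(w,w')\big).
$$
Here $\Gamma$ is smooth, odd and has no linear part, so it vanishes to third
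order. Let $\chi_j$ be a cut-off function between $D_j$ and the concentric ball
of radius $2R$. Define
$$
v_R=\begin{cases}
\exp(\hat w_2)\,u_1&\text{in }D_1,\\
\exp(\hat w_1)\,u_2&\text{in }D_2,\\
\exp_p\big(w_1+w_2+\chi_1\Gamma(w_1,w_2)+\chi_2\Gamma(w_2,w_1)\big)
&\text{in }D .
\end{cases}
$$
This map is tame. Put $\delta=e(v_R)-e(u_1)-e(u_2)$. Since
$e(\exp_pw)=|\n w|^2(1+O(|w|^2+|\n w|^2))$, Theorem \ref{t:multipole} gives
\begin{equation}\label{eq:outer}
\int_D\delta=2\int_D\n w_1\cdot\n w_2+O(R^{-4\ell-3})
=2\int_D\n h_1\cdot\n h_2+o(R^{-n}).
\end{equation}

In $D_1$ let $G=\exp(\hat w_2)$. Then
$G^{-1}\partial_iv_R=\partial_iu_1+\Theta_iu_1$, where
$$
\Theta_i=G^{-1}\partial_iG=\partial_i\hat w_2+Z_i,\qquad
Z_i=-\tfrac12[\hat w_2,\partial_i\hat w_2]+O(|w_2|^2|\n w_2|).
$$
The commutator annihilates $p$. Hence
$$
\sum_i|\Theta_iu_1|^2=|\n w_2|^2\big(1+O(|w_2|^2+|u_1-p|^2)\big).
$$
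Let $A$ and $J$ be the fields associated with $u_1$. Expanding the energy
density, we find
$$
\delta=2J\cdot\n w_2+2\sum_iA_i\cdot Z_iu_1+
|\n w_2|^2\,O\big(|u_1-p|^2+|\n u_1|^2+|w_2|^2+|\n w_2|^2\big).
$$
The last term has integral $O(R^{-2\ell-4})$, because $u_1-p\in W^{1,2}(\R^3)$.

We claim that the second term has integral $o(R^{-n})$. By
\eqref{eq:expansion}, $R^{2\ell_2+3}Z_i$ is bounded on $D_1$ and converges
pointwise to a constant skew matrix.
\begin{itemize}
\item[-] If $\ell_1=1$, then $\int_{D_1}|A|=O(\log R)$ and $n<2\ell_2+3$, which
suffices.
\item[-] If $\ell_1\geq2$, then $A\in L^1(\R^3)$. The divergence free fields
$(A_i\cdot\Theta u_1)_i$ in \eqref{eq:noether} are integrable, so they have
zero integral. By dominated convergence the term is $o(R^{-2\ell_2-3})$, and
$n\le2\ell_2+3$.
\end{itemize}
Since $\dive J=0$, we conclude from \eqref{eq:Jw} that
\begin{equation}\label{eq:inner}
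\int_{D_1}\delta=2\int_{\partial D_1}h_2\cdot\partial_\nu h_1+o(R^{-n}),
\end{equation}
where $\nu$ is the outer normal of the ball. The symmetric formula holds in
$D_2$.

We add these two formulas to \eqref{eq:outer} and integrate by parts in $D$:
$$
\int_{\R^3}\delta=2\int_{\partial D_1}
\big(h_2\cdot\partial_\nu h_1-h_1\cdot\partial_\nu h_2\big)+o(R^{-n}).
$$
By orthogonality of spherical harmonics, only the part of $h_2$ of degree
$\ell_1$ contributes. This part is $R^{-n}H_\xi$, which gives the stated
expansion.

It remains to compute the charge. The energies in $D$ tend to zero, and
$\Theta_i\to0$ in $L^2\cap L^\infty(D_1)$; the same holds in $D_2$. Hence
$\det(v_R,\n v_R)$, respectively $F_{v_R}$, differs from the sum of the
corresponding quantities for $u_1$ and $u_2$ by $o(1)$ in $L^1$, respectively
in $L^{3/2}$. When $m=2$, the mixed term $\int F_{u_1}\cdot\curl^{-1}F_{u_2}$
tends to zero, since translates to infinity converge weakly to zero. Thus
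$Q(v_R)\to k_1+k_2$, and by (A) equality holds for large $R$.
\end{pf}

\begin{pfn}{Theorem \ref{t:attr}}
Rotations of the domain and of the target preserve energy and charge. So we may
assume that $u_1$ and $u_2$ have the same limit $p$. The homogeneous function
$P_2|x|^{-2\ell_2-1}$ is not a polynomial, so $H_\xi\neq0$ for some $\xi$.

For $\rho\in SO(3)$ and $g\in SO(p^\perp)$ put
$$
\Phi(\rho,g)=\int_{\partial B_1}gP_1(\rho x)\cdot H_\xi(x).
$$
Since $\ell_1\geq1$, the mean of $\Phi$ in $\rho$ is zero. We check that
$\Phi\not\equiv0$, using that the spherical harmonics of degree $\ell_1$ form
an irreducible representation of $SO(3)$, over $\R$ and over $\mathbb C$.
\begin{itemize}
\item[-] If $m=3$, the matrices $g$ span all linear maps of $p^\perp$. So it is
enough to pair a nonzero component of $P_1$, suitably rotated, with a nonzero
component of $H_\xi$.
\item[-] If $m=2$, we identify $p^\perp$ with $\mathbb C$. The Hermitian
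product of $P_1\circ\rho$ and $H_\xi$ is nonzero for some $\rho$, and $g$
multiplies it by an arbitrary phase.
\end{itemize}
Hence $\Phi(\rho,g)>0$ for some $\rho$ and $g$. We apply Lemma \ref{l:inter} to
$gu_1(\rho\,\cdot)$ and $u_2$. For large $R$ we obtain a tame map of charge
$k_1+k_2$ and energy less than $I_{k_1}+I_{k_2}$.
\end{pfn}

\section{Proof of Theorem \ref{t:binding}}\label{sec:bind}

\begin{Lemma}\label{l:sum}
If $v_1,\dots,v_n$ are tame and $k=\sum_iQ(v_i)$, then
$I_k\le\sum_iE(v_i)$.
\end{Lemma}
\begin{pf}
After rotations of the target, $v_i=\exp_pw_i$ near infinity, with the same
$p$. Multiply $w_i$ by a cut-off function between $B_R$ and $B_{2R}$. As
$R\to\infty$, the energy and the charge of the new map converge to those of
$v_i$. By (A), the charge is unchanged for large $R$. The new maps equal $p$
outside $B_{2R}$. If we place them far apart, their energies add. So do their
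charges, as at the end of the proof of Lemma \ref{l:inter}.
\end{pf}

\begin{pfn}{Theorem \ref{t:binding}}
Let $k=k_1+\dots+k_n$ be as in (B), and let $u_i$ be a soliton of charge $k_i$.

To prove (i), take $j$ copies of each $u_i$. By the proof of Theorem
\ref{t:attr}, two copies of $u_1$ can be replaced by one tame map of charge
$2k_1$ and energy less than $2I_{k_1}$. Lemma \ref{l:sum} then gives
$$
I_{jk}<j\sum_iI_{k_i}\le j\,I_k .
$$

To prove (ii), suppose that two of the orders $\ell(u_i)$ differ by at most
two. Replacing this pair in the same way, we get
$I_k<\sum_iI_{k_i}\le I_k$, which is impossible. Finally, if $I_k$ is not
attained, then $n\geq2$, and so one of the $u_i$ has order at least four.
\end{pfn}

\end{document}
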